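\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\chh}{ch}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title[A point with $n+1$ barycentric hyperplanes]{Each convex body in $\R^n$ has a point with $n+1$ barycentric hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
In 1961 Gr\"unbaum asked whether each convex body in $\R^n$ has an interior point which is the centroid of at least $n+1$ hyperplane sections. This was known for $n\le 4$.

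We prove it in all dimensions, with no smoothness or genericity assumptions. The same argument proves the concurrent normals conjecture for all bodies of constant width.

The proof combines an analysis of births and deaths in a family of odd functions, a linking form, and Chern--Weil theory.
\end{abstract}

\maketitle

\section{Introduction}

A plane convex body always has a point which bisects three different chords. In 1961 B.~Gr\"unbaum \cite{Gr61} asked whether a convex body in $\R^n$ always has a point which is the centroid of $n+1$ hyperplane sections. He later published a positive answer \cite{Gr63}, which is repeated in \cite[A8]{CFG}. However, Z.~Pat\'akov\'a, M.~Tancer and U.~Wagner \cite{PTW} found a counterexample to a step of the argument, and the question was open again.

For $n\ge3$, four sections were obtained in \cite{PTW}. Recently X.~Jiao and H.~Zhu \cite{JZ} obtained five, which settles $n\le4$. For $n=2^l-2$, P.~Blagojevi\'c and R.~Karasev \cite{Kar,BK} guarantee $n/2+1$ sections. Here we answer the question for all $n$.

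\begin{definition}
Let $K\subset\R^n$ be a convex body, that is, a compact convex set with non-empty interior. A hyperplane $L$ is called barycentric for a point $p\in\Int K$ if $p$ is the centroid of $K\cap L$.
\end{definition}

\begin{theorem}\label{ThmMain}
Each convex body in $\R^n$, $n\ge 3$, has an interior point with at least $n+1$ barycentric hyperplanes. For odd $n$ there is a point with at least $n+2$ of them.
\end{theorem}

Gr\"unbaum also asked for a point on $n+1$ \textit{affine diameters}, that is, chords whose endpoints lie on two parallel support hyperplanes; see \cite{Gr63,BK}. Our proof covers this question under a regularity assumption.

\begin{theorem}\label{ThmDiam}
Let $n\ge3$.
\begin{enumerate}
\item Each convex body in $\R^n$ with $C^1$ boundary and $C^{1,1}$ support function has an interior point lying on at least $n+1$ affine diameters.
\item Each body of constant width in $\R^n$ has an interior point lying on normals from at least $2n+2$ boundary points.
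\end{enumerate}
\end{theorem}

Let us comment on these statements.
\begin{itemize}
\item The two natural candidates for the point in Theorem \ref{ThmMain} both fail. The centroid of $K$ may have a single barycentric hyperplane \cite{MTY,WXY}. For $n\ge4$ the point of maximal depth may have fewer than $n+1$ \cite{JZ}.
\item The concurrent normals conjecture asks for $2n$ normals to an arbitrary convex body. It was proven by E.~Heil for $n=3$, and by J.~Pardon for $C^{1,1}$ boundaries and $n=4$; see \cite{Par}. Theorem \ref{ThmDiam} confirms it for constant width. We claim nothing about normals to other bodies.
\item We do not know whether our bounds are optimal.
\end{itemize}

\medskip

A \textbf{related method} is that of I.~Nasonov and G.~Panina \cite{NP}, who find ten concurrent normals to a generic polytope in $\R^3$. They view normals as critical points, set the point in motion, record the births and deaths, and finish by a Morse count. Barycentric hyperplanes are critical points too, of an \textit{odd} function $f_p$ on the sphere. In \cite{NP} the point runs along a segment. We let it run over the whole body, as in \cite{Par}, and keep the record in a vector bundle whose rank jumps.

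For even $n$ the argument goes as follows. (1) The middle homology of $\{f_p<0\}$ carries a linking form, and so splits into a positive and a negative part. (2) By oddness, classes are born and die in antipodal pairs, and these pairs do not affect the Chern forms of the two parts. So a characteristic number $h$ is defined. (3) If the homology always has dimension less than $n$, then $h=0$. (4) A count of the births modulo $2$ shows that $h\neq0$. Odd $n$ is treated by adding one variable.

Several tools are borrowed. The form is a version of the Browder--Livesay form \cite{BrL}, and splitting a flat indefinite bundle goes back to Atiyah \cite{At}. Unitarized flat connections appear, for example, in \cite{BiL}. Our way of patching connections follows an idea of M.~Goresky and W.~Pardon \cite{GP}. Step (3) is modelled on the Berstein--Edmonds bound for branched coverings \cite{BE}.

\section{Definitions and preliminaries}

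Homology has complex coefficients unless stated otherwise.

\subsection{The volume function}

Assume that $0\in\Int K$ and $\vol K=1$. For $p\in\Int K$ and $u\in S^{n-1}$ put
$$f_p(u)=\vol\{x\in K:\ \langle x-p,u\rangle\ge0\}-\tfrac12 .$$
Let $L=L(p,u)$ be the hyperplane through $p$ cooriented by the normal $u$. Denote by $w(L)$ the area of $K\cap L$, and by $m(L)$ its centroid.

\begin{lemma}\label{LemGrad}
\begin{enumerate}
\item $f_p$ is odd. The value $f_p(u)$ is a continuous function of $L$. It strictly decreases from $1/2$ to $-1/2$ as $L$ is translated across $K$ in the direction $u$.
\item $f_p$ is of class $C^1$, and $\nabla f_p(u)=w(L)\,(m(L)-p)$. Here $w$ is positive and continuous, $m$ is locally Lipschitz, and $m(L)\in L\cap \Int K$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) is clear, and the derivative is computed in \cite[Section 3]{PTW}. In polar coordinates about a point of $L\cap\Int K$, both $w$ and $m$ are expressed by integrals of powers of the radial function of $K$. This function is locally Lipschitz in the center and the direction.
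\end{proof}

So barycentric hyperplanes for $p$ correspond to pairs $\pm u$ of critical points of $f_p$. We shall use nothing about $f_p$ except Lemma \ref{LemGrad}.

\begin{lemma}\label{LemBoundary}
There are a number $\tau>0$ and a compact set $K_0\subset\Int K$ such that for $p\notin K_0$ the function $f_p$ has no critical values in $[-\tau,\tau]$, and $\{f_p<t\}$ is contractible for $|t|\le\tau$.
\end{lemma}
\begin{proof}
Take $\max|f_0|<\tau<1/2$. The hyperplanes with $|f|\le\tau$ form a compact set; let $K_0$ be its image under $m$. This gives the first claim. Hence for $p\notin K_0$ the inclusions between the sets $\{f_p<t\}$, $|t|\le\tau$, are homotopy equivalences. By monotonicity,
$$\{f_p<-\tau\}\subset\{u:\langle p,u\rangle>0\}\subset\{f_p<\tau\}.$$
So one of these equivalences factors through a hemisphere.
\end{proof}

\begin{lemma}\label{LemMorse}
For almost every $p$, the function $f_p$ is a uniform limit of smooth Morse functions which have the same critical points and critical values as $f_p$, with fixed indices. For such $p$:
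\begin{enumerate}
\item $\dim H_k(\{f_p<b\},\{f_p<a\})$ is at most the number of critical points of index $k$ with value less than $b$.
\item If $0<k<n-1$ and there are $\nu$ critical points of index $k$, then there are at least $2\nu+2$ critical points.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $m$ is locally Lipschitz between $n$-manifolds. By Rademacher's theorem and the area formula, for almost every $p$ it has an invertible differential at each point of $m^{-1}(p)$. The map $u\mapsto L(p,u)$ is an immersion. So, in coordinates centered at a critical point, $\nabla f_p(x)=Ax+o(|x|)$ with $A$ invertible. The field $Ax$ is a locally uniform limit of the gradient fields $\nabla f_p(\varepsilon x)/\varepsilon$, so $A$ is symmetric.

Thus $f_p(x)=f_p(0)+\frac12\langle Ax,x\rangle+R(x)$, where $R=o(|x|^2)$ and $\nabla R=o(|x|)$. Multiply $R$ by a cutoff function of $x/\varepsilon$ which vanishes near $0$ and equals $1$ for $|x|\ge\varepsilon$. For small $\varepsilon$ no critical points appear. Then smooth the function away from the critical points.

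Now (1) and (2) follow from the Morse inequalities. For (1), note that any finite set of classes is carried by a pair $(\{g<b-\varepsilon\},\{g<a-\varepsilon\})$, where $g$ is an approximating function with $|g-f_p|<\varepsilon$.
\end{proof}

\subsection{Connections}

Let $\chh_k(\nabla)$ be the Chern character form of degree $2k$ of a connection $\nabla$. Let the bundle carry a Hermitian metric. The \textit{unitarization} of $\nabla$ is $\frac12(\nabla+\nabla^*)$, where $\nabla^*$ is the adjoint connection.

\begin{definition}
Let $E$ be a subbundle, and let $\lambda$ be a smooth function with values in $[0,1]$. Write a connection in block form with respect to $E$ and its orthogonal complement. To damp it along $E$ with weight $\lambda$ means to multiply the off-diagonal blocks by $1-\lambda$.
\end{definition}

Dampings commute whenever the corresponding orthogonal projections commute.

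\begin{lemma}\label{LemFlat}
Let $\nabla$ be flat. Damp its unitarization, with arbitrary weights, along finitely many flat subbundles whose orthogonal projections commute. The resulting connection has $\chh_k=0$ for all $k\ge1$.
\end{lemma}
\begin{proof}
Write $\nabla^*=\nabla+\zeta$. Both connections are flat, so the unitarization has curvature $-\zeta^2/4$. Since $\tr\zeta^{2k}=0$ for each matrix-valued $1$-form, this settles the case without damping.

By continuity we may assume that all the weights are less than $1$. Let $\Pi$ be the projection onto one of the subbundles, and put $a=1-\lambda\Pi$. The connection $a\nabla a^{-1}$ is flat and preserves all the subbundles. It is obtained from $\nabla$ by multiplying the only off-diagonal block by $1-\lambda$ and adding $-d\log(1-\lambda)\,\Pi$. The added term is self-adjoint, so unitarization removes it. Therefore the damped connection is the unitarization of $a\nabla a^{-1}$. Repeat this for the other subbundles.
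\end{proof}

For an isomorphism $\phi$ between bundles with connections $\nabla$ and $\nabla'$, let $\cs(\phi)$ be the Chern--Simons form of the segment from $\nabla$ to $\phi^*\nabla'$. It is additive under direct sums, and $d\cs(\phi)=\chh(\nabla')-\chh(\nabla)$. We need two classical facts.
\begin{description}
\item[K1] (Bott integrality.) The Chern character of a complex vector bundle on $S^{2s+2}$ has integer integral.
\item[K2] (See \cite{ABS}.) Clifford multiplication between the half-spinor spaces gives an odd smooth map $\gamma:S^{2s+1}\to U(2^s)$ which generates $\pi_{2s+1}(U)$. So the top component $\omega$ of $\cs(\gamma)$ has integral $\pm1$. Since $\gamma$ is odd, $\omega$ is invariant under the antipodal map.
\end{description}

\section{Proof of Theorems \ref{ThmMain} and \ref{ThmDiam}}

A \textit{singular zero} of a function is a critical point with value $0$.

\begin{prop}\label{PropRank}
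Let $N=2s+2\ge4$, and let $Q\subset\R^N$ be open and convex. Let $q\mapsto F_q$ be a continuous map from $Q$ to the odd functions in $C^1(S^{N-1})$. Assume that for some compact set $Q_0\subset Q$ and some orthogonal unit vectors $e,x_0$:
\begin{itemize}
\item[(i)] each $F_q$ has finitely many singular zeros, and for $q\notin Q_0$ they belong to $\{\pm e\}$;
\item[(ii)] $H_s(\{F_q<0\})=0$ for a dense set of $q\in Q\setminus Q_0$;
\item[(iii)] the map $j:Q\to\R^N$, $j(q)=\nabla F_q(x_0)+F_q(x_0)x_0$, is injective and has a zero.
\end{itemize}
Then $\dim H_s(\{F_q<0\})\ge N$ for all $q$ in a non-empty open set.
\end{prop}

Sections \ref{SecRank} and \ref{SecHalf} are devoted to this proposition.

\subsection*{Proof of Theorem \ref{ThmMain} modulo Proposition \ref{PropRank}}

We may assume that each $f_p$ has finitely many critical points. Fix $u_0\in S^{n-1}$. By Lemma \ref{LemGrad}, the value $f_p(u_0)$ determines the hyperplane $L(p,u_0)$, and then $\nabla f_p(u_0)$ determines $p$. Both vanish for $p=m(L)$, where $L$ is the hyperplane with normal $u_0$ and $f=0$.

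\medskip

\textbf{Case 1. $n=2s+2$.}

Put $N=n$, $Q=\Int K$, $Q_0=K_0$, $F_p=f_p$, $x_0=u_0$, and take any $e\perp u_0$. We have just checked (iii), and Lemma \ref{LemBoundary} gives (i) and (ii). By Proposition \ref{PropRank} and Lemma \ref{LemMorse}, some $f_p$ has $n$ critical points of index $s\ge1$ with negative values. The global minimum is one more critical point with a negative value. No two of them are antipodal, so we have $n+1$ hyperplanes.

\medskip

\textbf{Case 2. $n=2s+1$.}

Put $N=n+1$, $Q=\Int K\times\R$, $Q_0=K_0\times[0,\tau]$. For $(v,y)\in S^n\subset\R^n\times\R$ set
$$F_{p,t}(v,y)=|v|^2\big(f_p(v/|v|)+\tau y\big)-ty .$$
This is a continuous family of odd $C^1$ functions. Take $e=(0,1)$ and $x_0=(u_0,0)$. At $x_0$ the value is $f_p(u_0)$ and the gradient is $(\nabla f_p(u_0),\tau-t)$, so (iii) holds.

Away from the poles $\pm e$ use the coordinates $u=v/|v|$ and $y\in(-1,1)$. Then
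$$F_{p,t}=(1-y^2)\big(f_p(u)-g_t(y)\big),\qquad g_t(y)=\frac{ty}{1-y^2}-\tau y .$$
The function $g_t$ has critical points only for $0<t\le\tau$. These are $\pm y_t$ with $y_t\ge0$, and $g_t(\pm y_t)=\mp b$, where $0\le b<\tau$. At a singular zero, $u$ and $y$ are critical points of $f_p$ and $g_t$ with equal values. Together with Lemma \ref{LemBoundary}, this gives (i).

Put $\Omega=\{F_{p,t}<0\}$. If $t<0$ or $t\ge\tau$, then $g_t$ maps $(-1,1)$ monotonically onto $\R$, and $\Omega$ contracts to a pole along the meridians. If $0<t<\tau$, cover $\Omega$ by the open sets
$$\Omega_1=(\Omega\cap\{y<y_t\})\cup Z,\qquad \Omega_2=(\Omega\cap\{y>y_t\})\cup Z,$$
where $Z=\{f_p<-b\}\times(-y_t,1)=\Omega_1\cap\Omega_2$. Along the meridians, $\Omega_2$ contracts to $e$, and $\Omega_1$ deformation retracts to $\{f_p<b\}\times\{-y_t\}$. By excision,
\begin{equation}\label{EqSusp}
H_s(\Omega)\cong H_s(\{f_p<b\},\{f_p<-b\}).
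\end{equation}
This vanishes for $p\notin K_0$, so (ii) holds.

By Proposition \ref{PropRank}, the space \eqref{EqSusp} has dimension at least $n+1$ for an open set of pairs $(p,t)$ with $0<t<\tau$. By Lemma \ref{LemMorse}, some $f_p$ has $n+1$ critical points of index $s$, and hence at least $2n+4$ critical points. This gives $n+2$ hyperplanes. \qed

\subsection*{Proof of Theorem \ref{ThmDiam} modulo Proposition \ref{PropRank}}

In both parts the support function $h_K$ is $C^{1,1}$ away from the origin. For constant width $d$ this holds since both $h_K$ and $d\,|\cdot|-h_K$ are convex. In particular, $K$ is strictly convex. Redefine
$$w(L)=\frac1{h_K(u)+h_K(-u)},\qquad f_p(u)=w(L)\big(h_K(u)-\langle p,u\rangle\big)-\tfrac12 .$$
Let $m(L)$ be the point where $L$ meets the affine diameter $[\nabla h_K(-u),\nabla h_K(u)]$. Direct differentiation shows that Lemma \ref{LemGrad} remains true. So the above proof gives an interior point lying on the diameters of $n+1$ pairs $\pm u$.

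If $\partial K$ is $C^1$, a diameter determines $\pm u$, which proves (1). For constant width the diameter is parallel to $u$ and is a normal at both its endpoints, which proves (2). \qed

\section{Proof of Proposition \ref{PropRank}}\label{SecRank}

A helpful picture is the family $\cos3\varphi-q_1\cos\varphi-q_2\sin\varphi$ on the circle, with $s=0$ and reduced homology. The bundle $V$ constructed below has rank $2$ inside a curvilinear triangle and rank $0$ outside. It vanishes in one way along the sides and in another way at the cusps. The cusps account for the bundle $W$.

\subsection{Charts and clusters}

Fix a convex polytope $D\subset Q$ with $Q_0\subset\Int D$. For $q_0\in D$, surround the singular zeros of $F_{q_0}$ by disjoint open spherical \textit{caps}, centered at these zeros, of a common radius $\delta\le1/10$. There are $\eta>0$ and a relatively compact neighborhood $O\subset Q$ of $q_0$ such that for $q\in\overline O$
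\begin{equation}\label{EqCaps}
|F_q|+|\nabla F_q|>2\eta\quad\hbox{outside the concentric caps of half the radius.}
\end{equation}
If $q_0\in Q_0$, take $O$ disjoint from $\partial D$. Cover $D$ by finitely many such sets $O$. Let $\delta$ and $\eta$ now denote the smallest of their constants, and put $c=\delta\eta/5$.

Denote the given family by $F^0$. Replace it by a $C^1$-close smooth odd family $F$ such that $|F-F^0|<c/2$, the inequality \eqref{EqCaps} persists, and $j$ still has degree $\pm1$ on $D$ over $0$. By Sard's theorem, after adding a small generic linear function of $x$ we also have:
\begin{itemize}
\item $M=\{(q,x):\nabla F_q(x)=0\}$ is a transversally cut $N$-manifold;
\item $0$ is a regular value of $j$, with an odd number of preimages in $D$.
\end{itemize}

Next, cover $D$ by finitely many open balls $U_\alpha$, called \textit{charts}, as follows. Each chart lies in one of the sets $O$ and inherits its caps. Each chart has a \textit{threshold} $c_\alpha\in(c/2,c)$ such that $\pm c_\alpha$ are regular values of $F_q$ for all $q\in U_\alpha$. We may assume that $c_1<c_2<\dots$. If a chart meets $\partial D$, its caps (if any) are centered at $\pm e$.

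\begin{definition}
Let $A$ be a set of indices such that $U_A=\bigcap_{\alpha\in A}U_\alpha\neq\emptyset$. An $A$-cluster is a non-empty intersection of caps, one for each $\alpha\in A$.
\end{definition}

The $A$-clusters are disjoint. If $C$ is one of them, then $-C$ is another one.

Put $X^t=\{F_q<t\}$ and $H_k(a,b)=H_k(X^b,X^a)$. As long as $a$ and $b$ stay regular, these spaces form flat bundles over the parameter $q$. Let $H_k^C(a,b)$ be the image of $H_k(X^b\cap C,X^a\cap C)$ in $H_k(a,b)$.

\begin{lemma}\label{LemCluster}
Let $q\in U_A$, and let $-c<a<b<c$ be regular values.
\begin{enumerate}
\item $H_k(a,b)=\bigoplus_C H^C_k(a,b)$, where $C$ runs over the $A$-clusters. The summands are flat, and the exact sequences of triples split accordingly.
\item $H_k^C(a,b)$ is dual to $H^{-C}_{2s+1-k}(-b,-a)$.
\item If $F_q$ is a Morse function, then $\sum_k\dim H_k^C(a,b)$ has the parity of the number of critical points in $C$ with values in $(a,b)$.
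\end{enumerate}
\end{lemma}
\begin{proof}
Run the downward gradient flow on $X^c$ for the time $2c/\eta^2$. Suppose that a trajectory ends outside $X^{-c}$ and outside the caps of some $\alpha\in A$. Follow it backwards. Outside the half caps we have $|\nabla F_q|>\eta$, so the length covered there is at most $2c/\eta<\delta/2$. Hence the trajectory never meets the half caps, and $F_q$ drops along it by more than $2c$. This is impossible.

So the flow pushes $X^b$ into the union of $X^a$ and the clusters. By excision, the spaces $H_k^C(a,b)$ span $H_k(a,b)$.

Intersect a relative cycle with the antipodal image of another one. By Lefschetz duality this gives a perfect pairing of $H_k(a,b)$ and $H_{2s+1-k}(-b,-a)$. It vanishes on $H^C\times H^{C'}$ unless $C'=-C$. Therefore the sum is direct, and (2) holds. The maps of a triple do not enlarge supports. A relative cycle in $C$ remains one for nearby $q$, so the summands are flat.

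By additivity of the Euler characteristic, it suffices to check (3) for a thin interval around one critical value. There a basis is given by small descending discs, which lie in the clusters.
\end{proof}

\subsection{The linking form}

Denote the antipodal map by $\iota$. The set $X^{-c_\alpha}$ is disjoint from its antipodal image, so on $H_s(X^{-c_\alpha})$ we can define
$$B(\xi,\xi')=(\sqrt{-1})^{s+1}\operatorname{lk}(\xi,\iota\overline{\xi'}).$$
The linking number in $S^{2s+1}$ is $(-1)^{s+1}$-symmetric, and $\iota$ preserves orientation. So $B$ is Hermitian.

By Alexander duality, for a regular value $t$ the same formula pairs $H_s(X^t)$ and $H_s(X^{-t})$ perfectly. Hence $B$ descends to a nondegenerate form on
$$V_\alpha=H_s(X^{-c_\alpha})\big/\ker\big(H_s(X^{-c_\alpha})\to H_s(X^{c_\alpha})\big).$$
This is a flat bundle over $U_\alpha$, and $B$ is parallel. Since $X^{-c_\alpha}\subset\{F^0_q<0\}\subset X^{c_\alpha}$, we have
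$$\rk V_\alpha\le\dim H_s(\{F^0_q<0\})\quad\hbox{for all }q\in U_\alpha .$$
So \textit{it suffices to find $\alpha$ with $\rk V_\alpha\ge N$}. Besides, (ii) implies that $V_\alpha=0$ if $U_\alpha$ meets $\partial D$.

Now we compare the charts. Let $A=\{\alpha_0<\dots<\alpha_r\}$, and write $t_i=c_{\alpha_i}$, $V=V_{\alpha_0}$. Over $U_A$, let $I_i$ be the kernel of $V\to H_s(X^{t_i})$, and let $E_i$ be the image of $H_s(X^{-t_i})\to V$. We get two flat flags
$$0=I_0\subset\dots\subset I_r\subset I_{r+1}=V,\qquad V=E_0\supset\dots\supset E_r\supset E_{r+1}=0 ,$$
where the last terms are added by convention. By Alexander duality, $I_i$ and $E_i$ are $B$-orthogonal complements of each other. The definitions give
\begin{equation}\label{EqSubq}
V_{\alpha_l}=E_l/(E_l\cap I_l),
\end{equation}
compatibly with the flat structures, the forms, and the flags.

The form $B$ is nondegenerate on $W=I_r/(I_r\cap E_r)$. For $i\le r$, let $I_i^C\subset V$ be the image of $H^C_{s+1}(-t_0,t_i)$ under the boundary map. Let $W^C$ be the image of $I_r^C$ in $W$. Call a subspace of $W$ \textit{homogeneous} if it is the sum of its intersections with the $W^C$.

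\begin{lemma}\label{LemW}
$W=\bigoplus_CW^C$ is a sum of flat subbundles, and $B(W^C,W^{C'})=0$ unless $C'=-C$. The flags induced on $W$ consist of homogeneous subspaces.
\end{lemma}
\begin{proof}
By Lemma \ref{LemCluster}, $I_i=\sum_CI_i^C$. An element of $I_r^C$ is represented by a cycle that bounds in $C$. This gives the orthogonality, and the sum is direct because $B$ is nondegenerate on $W$. So the image of $I_i$ is homogeneous. Hence so is its $B$-orthogonal complement, which is the image of $E_i\cap I_r$.
\end{proof}

\subsection{Adapted metrics}

\begin{definition}
A Hermitian metric on $V$ is $A$-adapted if
\begin{enumerate}
\item $B(\xi,\xi')=\langle J\xi,\xi'\rangle$ with $J^2=1$;
\item the orthogonal projections onto all the $I_i$ and $E_j$ commute;
\item the $W^C$ are mutually orthogonal, where $W$ is identified with the orthogonal complement of $I_r\cap E_r$ in $I_r$.
\end{enumerate}
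\end{definition}

An adapted metric gives an orthogonal decomposition
\begin{equation}\label{EqSplit}
V=\bigoplus_{1\le i,j\le r+1}V_{ij},\qquad I_l=\bigoplus_{i\le l}V_{ij},\qquad E_l=\bigoplus_{j>l}V_{ij}.
\end{equation}
Here $W=\bigoplus_{i,j\le r}V_{ij}$. By Lemma \ref{LemW}, for $i,j\le r$ we have $V_{ij}=\bigoplus_CV_{ij}^C$, where $V_{ij}^C=V_{ij}\cap W^C$.

The spaces $V_{ij}^C$, together with the $V_{ij}$ with $\max(i,j)=r+1$, are called the \textit{pieces}. Since $JI_l$ is the orthogonal complement of $E_l$, we have
$$JV_{ij}=V_{ji},\qquad JV^C_{ij}=V_{ji}^{-C}.$$
So $J$ arranges all the pieces except $V_{r+1,r+1}$ in pairs.

Let $A'\subset A$ and $\min A'=\alpha_l$. Identify $V_{\alpha_l}$ with $\bigoplus_{i,j>l}V_{ij}$ by \eqref{EqSubq}. \textit{The restricted metric is $A'$-adapted, and each $A'$-piece is a sum of $A$-pieces.} Only the clusters need a comment. By Lemma \ref{LemCluster}, the summand of an $A'$-cluster $C'$ is spanned by boundaries of chains lying in the $A$-clusters $C\subset C'$. Such a boundary also represents an element of $I_r^C$, so its class lies in $\bigoplus V_{ij}^C$.

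\begin{lemma}\label{LemMetric}
After shrinking the charts, there are smooth metrics on all the $V_\alpha$ with the following property. Over each $U_A$ the metric of $V_{\alpha_0}$ is $A$-adapted, and it restricts to the metrics of the $V_{\alpha_l}$.
\end{lemma}
\begin{proof}
We first show that the $A$-adapted metrics on a fiber form a non-empty contractible manifold. Call a \textit{splitting} any direct sum decomposition \eqref{EqSplit} in which the $V_{ij}$ with $i,j\le r$ have homogeneous images in $W$. Splittings exist. Indeed, any two flags admit a decomposition \eqref{EqSplit}, and we can then decompose $\bigoplus_{i,j\le r}V_{ij}\cong W$ anew, treating each $W^C$ separately.

Let $G$ be the group of automorphisms of $V$ which preserve both flags and all the $W^C$, and act trivially on the quotients
\begin{equation}\label{EqGr}
(I_i\cap E_{j-1})/(I_{i-1}\cap E_{j-1}+I_i\cap E_j).
\end{equation}
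It is a unipotent algebraic group, and it acts simply transitively on the splittings.

Each splitting $\mathcal S$ has a dual splitting $\mathcal S^\vee$. Its $(i,j)$ summand is the $B$-orthogonal complement of the sum of all summands of $\mathcal S$ except $V_{ji}$. Duality is an involution, and $(g\mathcal S)^\vee=g^\vee\mathcal S^\vee$, where $g^\vee$ is the inverse of the $B$-adjoint of $g$. If $\mathcal S^\vee=g\mathcal S$, then $g^\vee=g^{-1}$, so $g^{1/2}\mathcal S$ is self-dual. Thus the self-dual splittings form one orbit of the real unipotent group $\{g\in G:g^\vee=g\}$, which is contractible.

An adapted metric is the same as the following data:
\begin{itemize}
\item a self-dual splitting;
\item a metric on one piece from each pair (the other piece gets the $B$-dual metric);
\item a maximal $B$-positive subspace of $V_{r+1,r+1}$.
\end{itemize}
Each choice ranges over a contractible manifold, as required.

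Now take closed balls $Z_\alpha\subset U_\alpha$ whose interiors cover $D$. We construct an $A$-adapted metric near $Z_A=\bigcap_{\alpha\in A}Z_\alpha$ by downward induction on $|A|$. The metrics for the larger sets $\widetilde A\supsetneq A$ restrict to $A$-adapted metrics near the $Z_{\widetilde A}$. These agree near the intersections, since $Z_{A_1}\cap Z_{A_2}=Z_{A_1\cup A_2}$. By contractibility, the resulting germ extends to a neighborhood of $Z_A$. Finally, replace $U_\alpha$ by $\Int Z_\alpha$.
\end{proof}

Fix such metrics. Let $V_\alpha^\pm$ be the eigenbundles of $J$.

\subsection{The characteristic number}

Choose smooth functions $\lambda_\alpha$ with values in $[0,1]$ and compact support in $U_\alpha$ such that the sets $U'_\alpha=\Int\{\lambda_\alpha=1\}$ cover $D$. Put $U'_A=\bigcap_{\alpha\in A}U'_\alpha$.

Define a connection $\nabla_\alpha$ on $V_\alpha$ as follows. Unitarize the flat connection. Then, for each $\beta>\alpha$, damp the result with weight $\lambda_\beta$ along the two subbundles $I$ and $E$ given by the threshold $c_\beta$.

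\begin{lemma}\label{LemConn}
The connection $\nabla_\alpha$ preserves $V_\alpha^\pm$. Over $U'_A$, the connection $\nabla_{\alpha_0}$ preserves each piece, and $\chh_k=0$ on each piece for $k\ge1$. Its restriction to $V_{\alpha_l}$ equals $\nabla_{\alpha_l}$.
\end{lemma}
\begin{proof}
The flat connection $\nabla$ preserves $B$, so $\nabla^*=J\nabla J$. Hence the unitarization commutes with $J$. Conjugation by $J$ interchanges the two dampings of each $\beta$. This proves the first claim.

Over $U'_A$, perform first the dampings with $\beta\in A$, which have weight $1$. They leave on each $V_{ij}$ the unitarization of the flat connection of the quotient \eqref{EqGr}. The $V_{ij}^C$ are flat and mutually orthogonal, so the same holds for each piece. The other dampings are along subbundles which are sums of pieces for a larger set of indices. So they preserve each $A$-piece, and act on it as dampings along flat subbundles with commuting projections. Lemma \ref{LemFlat} applies.

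For the last claim, perform first the dampings with $\beta=\alpha_l$. By \eqref{EqSubq}, they leave on $V_{\alpha_l}$ its own unitarized flat connection. The dampings with $\beta<\alpha_l$ do not change it, and those with $\beta>\alpha_l$ are the ones that define $\nabla_{\alpha_l}$.
\end{proof}

Thus for $\alpha<\beta$ we have a parallel decomposition
$$V_\alpha=V_\beta\oplus Y_{\alpha\beta}\quad\hbox{over }U'_\alpha\cap U'_\beta ,$$
where $Y_{\alpha\beta}$ is a sum of pairs of pieces $Y\oplus JY$. Both eigenbundles of $J$ in $Y\oplus JY$ are isomorphic to $Y$ as bundles with connection, via $\xi\mapsto\xi\pm J\xi$. We draw two conclusions.
\begin{enumerate}
\item $\rk V_\alpha^+-\rk V_\alpha^-$ does not change from chart to chart. It vanishes near $\partial D$, so $\rk V_\alpha^+=\rk V_\alpha^-$ throughout $D$.
\item For $k\ge1$ the forms $\chh_k(V_\alpha^\pm)$ agree on the overlaps of the sets $U'_\alpha$. They define closed forms $\chh_k^\pm$ on $D$, which vanish near $\partial D$.
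\end{enumerate}
Put
$$h=\int_D\big(\chh_{s+1}^+-\chh_{s+1}^-\big).$$

\begin{prop}\label{PropHalf}
$2^sh\in\frac12+\Z$. In particular, $h\ne0$.
\end{prop}

\subsection*{Proof of Proposition \ref{PropRank} modulo Proposition \ref{PropHalf}}

Suppose that $\rk V_\alpha<2s+2$ for all $\alpha$. Then $\rk V_\alpha^\pm\le s$, so the Chern forms $c_{s+1}(V_\alpha^\pm)$ vanish identically. By Newton's identities, $\chh^\pm_{s+1}$ is then a linear combination of products of two or more forms $\chh_k^\pm$ with $1\le k\le s$. The coefficients do not depend on the chart.

In each product the first factor is exact, since $D$ is convex. The other factors are closed and vanish near $\partial D$. By Stokes' theorem $h=0$, which contradicts Proposition \ref{PropHalf}. \qed

\section{Proof of Proposition \ref{PropHalf}}\label{SecHalf}

We assign to each piece a position in $\R^{N+1}$. The pieces born on the walls between the charts then sweep out a cycle. We show that its degree is odd, and that half of this degree equals $2^sh$ modulo integers.

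\subsection{The cycle of births}

Take a smooth partition of unity $\rho_\alpha$ near $D$ with supports in the $U'_\alpha$. Call $A$ \textit{admissible} at $q$ if $q\in U'_A$ and $A$ contains each $\alpha$ with $q\in\operatorname{supp}\rho_\alpha$. A union of admissible sets is admissible.

For an admissible $A$, the numbers $\pm t_0,\dots,\pm t_r$ cut $\R$ into open intervals, called \textit{bands}. The function
$$\theta_q(y)=\operatorname{sign}(y)\sum_{c_\alpha<|y|}\rho_\alpha(q)$$
is constant on each band. For a cluster $C$, average the centers of its caps with the weights $\rho_\alpha(q)$, and normalize. The resulting unit vector $u_C(q)$ lies within the distance $1/10$ of each point of $C$.

\begin{definition}
For bands $T\le T'$ and a cluster $C$ put
$$P_{T,T',C}(q)=\Big(\big(1+\theta_q(T)\big)\big(1-\theta_q(T')\big)\,u_C(q),\ \ \theta_q(T)+\theta_q(T')\Big)\in\R^N\times\R .$$
The position $P_Y$ of a piece $Y=V_{ij}^C$ or $Y=V_{ij}$ is given by this formula with $T=(-t_j,-t_{j-1})$ and $T'=(t_{i-1},t_i)$, where $t_{r+1}=\infty$.
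\end{definition}

If one of the bands is unbounded, the point lies on the \textit{axis} $0\times\R$, and no cluster is needed. The formula implies:
\begin{description}
\item[P1] $P_{-T',-T,-C}=-P_{T,T',C}$. In particular, $P_{JY}=-P_Y$.
\item[P2] If $A$ is enlarged, the bands, clusters and pieces are subdivided, but the positions do not change.
\item[P3] If $\rho_\alpha(q)>0$ and $P_{T,T',C}(q)=0$, then $T$ lies below $-c_\alpha$ and $T'$ lies above $c_\alpha$. For a piece this means that it lies in $V_\alpha$.
\end{description}

Triangulate $D$ so finely that each $N$-simplex $\Delta$ has a set $A(\Delta)$ admissible at all its points, and an index $\alpha(\Delta)$ with $\rho_{\alpha(\Delta)}>0$ on $\Delta$. Orient the simplices as $D$. Using the $A(\Delta)$-pieces, define singular chains in $\R^{N+1}$:
$$\Sigma=\sum_\Delta\ \sum_{Y\subset V_{\alpha(\Delta)}}\rk Y\cdot P_Y|_\Delta,\qquad \Gamma=\partial\Sigma .$$

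A \textit{wall} is a common facet $\sigma$ of two simplices with $\alpha=\alpha(\Delta)<\beta=\alpha(\Delta')$. We orient it as a part of $\partial\Delta$. By P2, the contributions of $V_\beta$ from its two sides cancel. Facets between simplices with equal indices contribute nothing, and neither do the facets in $\partial D$. Therefore
\begin{equation}\label{EqGamma}
\Gamma=\sum_{\sigma}\ \sum_{Y\subset Y_{\alpha\beta}}\rk Y\cdot P_Y|_\sigma ,
\end{equation}
where $\sigma$ runs over the walls. By P3, the cycle $\Gamma$ avoids the origin.

Let $\mathcal N$ be the set of non-zero vectors $(v,y)$ such that $v=0$ or $v/|v|$ lies within the distance $1/10$ of $\pm e$. It has the homotopy type of a circle, and $S^N\setminus\mathcal N$ is connected.

Fix a generic $z\in S^N\setminus\mathcal N$. By dimension, the line $\R z$ contains no non-zero value of a position map on the $(N-1)$-skeleton. Let $\pi:\R^{N+1}\setminus\R z\to S^{N-1}$ be the orthogonal projection along $z$, followed by normalization. Denote by $\deg\Gamma$ the degree of the cycle $\pi_*\Gamma$. Up to sign, it is the linking number of $\Gamma$ with the line.

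\subsection{Counting modulo 2}

\begin{lemma}\label{LemOdd}
$\deg\Gamma$ is odd.
\end{lemma}
\begin{proof}
All numbers and chains in this proof are taken modulo $2$.

\medskip

\textbf{Step 1. Multiplicities.} Put
$$\kappa^C(a,b)=\sum_{k\le s}\dim H_k^C(a,b),\qquad \chi^C(a,b)=\sum_{k}\dim H^C_k(a,b),$$
and let both be zero for $a\ge b$. For bounded bands $T=(a,a')\le T'=(b',b)$ put
$$\mu^C(T,T')=\kappa^C(a,b)+\kappa^C(a',b)+\kappa^C(a,b')+\kappa^C(a',b').$$
Equivalently, $\kappa^C(a,b)$ is the sum of $\mu^C$ over all pairs of bands $T\le T'$ inside $(a,b)$. So $\mu$ is additive under subdivision of bands. By Lemma \ref{LemCluster}, it is also additive under subdivision of clusters.

The same lemma gives $\kappa^C(a,b)+\kappa^{-C}(-b,-a)=\chi^C(a,b)$. The function $\chi^C$ is additive in the interval. Hence
\begin{equation}\label{EqSym}
\mu^C(T,T')+\mu^{-C}(-T',-T)=\begin{cases}\chi^C(T),&T=T',\\ 0,&T\ne T'.\end{cases}
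\end{equation}

Let us show that for the bands of a piece $V_{ij}^C$,
\begin{equation}\label{EqMu}
\mu^C(T,T')=\rk V^C_{ij}.
\end{equation}
The sum $\sum_{i'\le i,\,j'\le j}\rk V^C_{i'j'}$ is the rank of the image of $I_i^C$ in $V/E_j$. By the exact sequence of the pair $(X^{-t_0},X^{-t_j})$, this image is isomorphic to $\operatorname{Im}\partial_{ij}/\operatorname{Im}\partial_{0j}$, where
$$\partial_{ij}:H^C_{s+1}(-t_0,t_i)\to H_s^C(-t_j,-t_0)$$
is the boundary map. The exact sequence of the triple, cut off at this map, gives
$$\rk\partial_{ij}=\kappa^C(-t_j,-t_0)+\kappa^C(-t_0,t_i)+\kappa^C(-t_j,t_i).$$
Take the difference in $i$ and then in $j$. Only the last term survives, and we get \eqref{EqMu}.

\medskip

\textbf{Step 2. A second filling of $\Gamma$.} Consider the chain
$$\Xi=\sum_\Delta\ \sum_{C,\ T\le T'}\mu^C(T,T')\cdot P_{T,T',C}|_\Delta ,$$
where the bands are bounded. Enlarging $A$ subdivides the old terms and adds terms lying on the axis. So by P2 and additivity, the contributions to $\partial\Xi$ from the two sides of an interior facet cancel, up to terms on the axis. Over $\partial D$ we have $u_C=\pm e$. Thus $\partial\Xi$ lies in $\mathcal N\cup\{0\}$.

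Delete from $\Xi$ the terms with $T$ below $-c_{\alpha(\Delta)}$ and $T'$ above $c_{\alpha(\Delta)}$. By P3, the remaining chain $\Xi'$ avoids the origin. By \eqref{EqMu}, the deleted terms form $\Sigma$, up to terms on the axis. So $\partial\Xi'+\Gamma$ is an $(N-1)$-cycle in $\mathcal N$. It bounds in $\mathcal N$, since $N-1\ge3$.

Therefore $\deg\Gamma$ is the intersection number of $\Xi'$ with the line $\R z$. This equals the intersection number of the ray $\R_+z$ with the sum of $\Xi'$ and its antipodal image. By P1 and \eqref{EqSym}, this sum is
\begin{equation}\label{EqTotal}
\sum_\Delta\ \sum_{C,\,T}\chi^C(T)\cdot P_{T,T,C}|_\Delta .
\end{equation}

\medskip

\textbf{Step 3. The manifold of critical points.} Let $M_D$ be the part of $M$ over $D$. Define $\Phi:M_D\to S^N$ by normalizing the vector
$$\big((1-\theta^2)\,u_C(q),\ 2\theta\big),\qquad \theta=\theta_q(F_q(x)).$$
Here $C$ is the cluster containing $x$; it exists by \eqref{EqCaps} unless $|\theta|=1$. The map is smooth, since $\pm c_\alpha$ are regular values over the support of $\rho_\alpha$.

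By Sard's theorem, the parameters $q$ with non-Morse $F_q$ form a null set. So do their images in $S^N$ under the normalized position maps, and the generic point $z$ avoids these images. By Lemma \ref{LemCluster}, (3), the intersection number of \eqref{EqTotal} with $\R_+z$ is the degree of $\Phi$ over $z$.

Now deform $\Phi$. First move $u_C(q)$ to $x$ along the shortest arc. Then move $\theta$ linearly to $F_q(x)/c$, truncated to $[-1,1]$. Over $\partial D$, a critical point either lies within the distance $1/10$ of $\pm e$, or has $|F_q(x)|>c$. So the part of $M$ over $\partial D$ is mapped to $\mathcal N$ throughout, and the degree over the connected set $S^N\setminus\mathcal N$ does not change.

For the new map, the preimages of $(x_0,0)$ are the pairs $(q,x_0)$ with $j(q)=0$. They are regular. Indeed, a tangent vector $(\dot q,\dot x)$ to $M$ in the kernel of the differential has $\dot x=0$ and $dj(\dot q)=0$, so it is zero. The number of these preimages is odd.
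\end{proof}

\subsection{Integrality}

\begin{lemma}\label{LemInt}
$2^sh+\frac12\deg\Gamma\in\Z$.
\end{lemma}
\begin{proof}
Let $D_\alpha$ be the union of the simplices with $\alpha(\Delta)=\alpha$. Put $\mathcal V^\pm_\alpha=V_\alpha^\pm\otimes\CC^{2^s}$. By P3 and the choice of $z$, near $D_\alpha\cap D_\beta$ the positions of the pieces $Y\subset Y_{\alpha\beta}$ avoid the line $\R z$. Let $\phi_{\alpha\beta}$ act on $Y\otimes\CC^{2^s}$ as $1\otimes\gamma(\pi P_Y)$, with $\gamma$ from K2.

By P2 this does not depend on the admissible set, and $\phi_{\alpha\beta'}=\phi_{\alpha\beta}\oplus\phi_{\beta\beta'}$ for $\alpha<\beta<\beta'$. By P1 and oddness of $\gamma$, the operator anticommutes with $J$. So it restricts to an isomorphism
$$\phi_{\alpha\beta}:Y^+_{\alpha\beta}\otimes\CC^{2^s}\to Y^-_{\alpha\beta}\otimes\CC^{2^s}.$$

The Chern character is multiplicative, so a pair of pieces $Y,JY$ contributes $\chh(Y)\wedge(\pi P_Y)^*\cs(\gamma)$ to $\cs(\phi_{\alpha\beta})$. By Lemma \ref{LemConn}, $\chh(Y)=\rk Y$. Since $\omega$ is invariant under the antipodal map, in degree $N-1$ we get
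\begin{equation}\label{EqCS}
\cs(\phi_{\alpha\beta})=\frac12\sum_{Y\subset Y_{\alpha\beta}}\rk Y\cdot(\pi P_Y)^*\omega .
\end{equation}

Next we assemble these data into one vector bundle. By downward induction on $\alpha$, choose smooth surjective bundle maps
$$\psi_\alpha:\CC^N\oplus\mathcal V_\alpha^+\to\mathcal V_\alpha^-\quad\hbox{near }D_\alpha$$
such that $\psi_\alpha=\psi_\beta\oplus\phi_{\alpha\beta}$ near $D_\alpha\cap D_\beta$ for all $\beta>\alpha$. These prescriptions agree near triple intersections. They extend over $D_\alpha$, since the space of surjections $\CC^{N+k}\to\CC^k$ is $2N$-connected.

The kernels of the $\psi_\alpha$ glue to a bundle $\mathcal E$ on $D$, which equals $\CC^N$ near $\partial D$. Give it a connection which is trivial near $\partial D$. By K1, applied to $D/\partial D$, the number $\int_D\chh_{s+1}(\mathcal E)$ is an integer.

The map $\psi_\alpha$ and the orthogonal projection onto its kernel give an isomorphism $\CC^N\oplus\mathcal V_\alpha^+\to\mathcal E\oplus\mathcal V_\alpha^-$. Let $\Theta_\alpha$ be its Chern--Simons form of degree $N-1$. Then
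$$d\Theta_\alpha=\chh_{s+1}(\mathcal E)-2^s\big(\chh^+_{s+1}-\chh_{s+1}^-\big),\qquad \Theta_\alpha-\Theta_\beta=\cs(\phi_{\alpha\beta}),$$
and $\Theta_\alpha=0$ near $\partial D$. Apply Stokes' theorem to $\Theta_{\alpha(\Delta)}$ on each simplex $\Delta$, and sum. By \eqref{EqGamma} and \eqref{EqCS},
$$\int_D\chh_{s+1}(\mathcal E)-2^sh=\sum_\sigma\int_\sigma\cs(\phi_{\alpha\beta})=\frac12\int_{\pi_*\Gamma}\omega=\pm\frac12\deg\Gamma .$$
The lemma follows.
\end{proof}

Lemmas \ref{LemOdd} and \ref{LemInt} give Proposition \ref{PropHalf}. With it, Proposition \ref{PropRank} and both theorems are established.

\begin{thebibliography}{99}

\bibitem{At} M. F. Atiyah, {\em The signature of fibre-bundles}, in: Global Analysis (Papers in Honor of K. Kodaira), Univ. Tokyo Press, 1969, 73--84.

\bibitem{ABS} M. F. Atiyah, R. Bott, A. Shapiro, {\em Clifford modules}, Topology, 3 (1964), suppl. 1, 3--38.

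\bibitem{BE} I. Berstein, A. L. Edmonds, {\em The degree and branch set of a branched covering}, Invent. Math., 45 (1978), 213--220.

\bibitem{BiL} J.-M. Bismut, J. Lott, {\em Flat vector bundles, direct images and higher real analytic torsion}, J. Amer. Math. Soc., 8 (1995), 291--363.

\bibitem{BK} P. V. M. Blagojevi\'c, R. Karasev, {\em Local multiplicity of continuous maps between manifolds}, arXiv:1603.06723.

\bibitem{BrL} W. Browder, G. R. Livesay, {\em Fixed point free involutions on homotopy spheres}, Bull. Amer. Math. Soc., 73 (1967), 242--245.

\bibitem{CFG} H. T. Croft, K. J. Falconer, R. K. Guy, {\em Unsolved problems in geometry}, Springer, New York, 1991.

\bibitem{GP} M. Goresky, W. Pardon, {\em Chern classes of automorphic vector bundles}, Invent. Math., 147 (2002), 561--612.

\bibitem{Gr61} B. Gr\"unbaum, {\em On some properties of convex sets}, Colloq. Math., 8 (1961), 39--42.

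\bibitem{Gr63} B. Gr\"unbaum, {\em Measures of symmetry for convex sets}, Proc. Sympos. Pure Math., 7, Amer. Math. Soc., 1963, 233--270.

\bibitem{JZ} X. Jiao, H. Zhu, {\em Barycentric cuts at maximal depth and a five-cut theorem}, arXiv:2608.01721.

\bibitem{Kar} R. N. Karasev, {\em Multiplicity of continuous maps between manifolds}, arXiv:1002.0660.

\bibitem{MTY} S. Myroshnychenko, K. Tatarko, V. Yaskin, {\em Answers to questions of Gr\"unbaum and Loewner}, arXiv:2404.15188.

\bibitem{NP} I. Nasonov, G. Panina, {\em Each generic polytope in $\R^3$ has a point with ten normals to the boundary}, arXiv:2411.12745.

\bibitem{Par} J. Pardon, {\em Concurrent normals to convex bodies and spaces of Morse functions}, Math. Ann., 352 (2012), 55--71.

\bibitem{PTW} Z. Pat\'akov\'a, M. Tancer, U. Wagner, {\em Barycentric cuts through a convex body}, Discrete Comput. Geom., 68 (2022), 1133--1154.

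\bibitem{WXY} S. Wang, G. Xiong, K. Yang, {\em A complete solution to the Gr\"unbaum--Loewner centroid problems}, arXiv:2606.19865.

\end{thebibliography}

\end{document}
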